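\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\renewcommand{\H}{\mathcal H^n}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\id}{\operatorname{id}}
\newcommand\eps{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[The projection theorem in metric spaces]{The Besicovitch-Federer projection theorem holds in every metric space for almost every Lipschitz map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a subset of a metric space with $\sigma$-finite $\H$-measure is purely $n$-unrectifiable if and only if its image under almost every Lipschitz map into $\R^n$ has Lebesgue measure zero. The exceptional maps form a set that is both Haar null and meagre in the Lipschitz norm. As a consequence, the failure of the linear projection theorem in Banach spaces disappears after an arbitrarily small Lipschitz perturbation of the set. However, no infinite dimensional Banach space admits a single measure on Lipschitz maps that works for all sets.
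\end{abstract}
\maketitle

\section{Introduction}

Fix an integer $n\ge 1$, and let $\H$ be the $n$-dimensional Hausdorff measure on a metric space $X$. A set $S\subset X$ is \emph{purely unrectifiable} if $\H(S\cap\varphi(A))=0$ whenever $A\subset\R^n$ and $\varphi\colon A\to X$ is Lipschitz. We will say that a map $f\colon X\to\R^n$ is \emph{faithful} on a set $E\subset X$ if, for every $S\subset E$,
$$f(S)\text{ has Lebesgue measure zero}\iff S\text{ is purely unrectifiable.}$$
The Besicovitch-Federer projection theorem \cite[Theorem 18.1]{mattila}, together with its elementary converse, says that if $E\subset\R^N$ has $\sigma$-finite $\H$-measure, then almost every linear map $\R^N\to\R^n$ is faithful on $E$.

One would like to have such a theorem outside Euclidean spaces. In a Banach space, the words ``almost every'' can be interpreted by means of Aronszajn null or Haar null sets, see \cite{b-lindenstrauss}. For $n=1$, De Pauw \cite{depauw} disproved the Aronszajn null version in $\ell_2$. Bate, Cs\"ornyei and Wilson \cite{bcw} then asked about the Haar null version, and disproved it as well. They found, in each infinite dimensional separable Banach space, a purely unrectifiable set of finite length that no non-zero linear functional maps onto a null set.

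The positive results obtained since then use Lipschitz maps, and replace measure by Baire category. Bate \cite{bate} proved that if $S$ is purely unrectifiable, has finite measure and has positive lower density almost everywhere, then the maps with $\H(f(S))=0$ are residual among the bounded 1-Lipschitz maps $X\to\R^m$, in the supremum norm. Bate and Weigt \cite{bate-weigt} removed the density assumption, and Tak\'a\v c \cite{takac} obtained related bounds on the dimension of typical images. These theorems do not provide a measure on the space of maps. Moreover, the perturbations that they use collapse whole directions, so they are not small in the Lipschitz norm. In the classical theorem, by contrast, a random rotation through an arbitrarily small angle is enough.

In this paper we prove an almost everywhere projection theorem in an arbitrary metric space. Let $\Lip(X,\R^n)$ be the Banach space of Lipschitz maps with the norm $|f(x_0)|+\Lip f$. A subset of a Banach space is \emph{Haar null} if it lies in a Borel set all of whose translates are null for some compactly supported probability measure \cite{b-lindenstrauss,hsy}.

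\begin{theorem}\label{thm}
Let $X$ be a metric space and let $E\subset X$ have $\sigma$-finite $\H$-measure. There is a bounded Lipschitz map $h\colon X\to\R^n$ such that, for every Lipschitz $g\colon X\to\R^n$, the map
$$g+Mh$$
is faithful on $E$ for Lebesgue almost every $n\times n$ matrix $M$. The maps that are not faithful on $E$ form a Haar null and meagre subset of $\Lip(X,\R^n)$.
\end{theorem}

No doubling, density or embeddability assumption is made. For $n=1$ and $E$ purely unrectifiable, the theorem gives one function $h$ such that $(g+th)(E)$ is null for every Lipschitz $g$ and almost every $t\in\R$. For maps into $\R^n$, it also implies the density of maps with null image in the supremum norm, which is the main point of the theorem of Bate and Weigt: if $g$ is bounded and 1-Lipschitz, then so is $(1-\eps)g+Mh$ for all small $M$.

Theorem \ref{thm} has consequences for linear maps. The space $X$ embeds isometrically into its Lipschitz-free space, and the bounded linear maps on that space are the Lipschitz maps on $X$ that vanish at $x_0$ (see \cite{weaver}). So every metric space has an isometric copy in a Banach space for whose subsets the Haar null version of the linear projection theorem is true. In a given Banach space, we show that all counterexamples are unstable.

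\begin{theorem}\label{thm:linear}
Let $X$ be a Banach space of dimension greater than $n$, let $E\subset X$ have $\sigma$-finite $\H$-measure, and let $0<\eps<1$. There is a map $\Phi\colon X\to X$ such that $\Phi-\id$ is $\eps$-Lipschitz, is bounded by $\eps$, has its range in an $(n+1)$-dimensional subspace, and the following holds. The set of bounded linear maps $X\to\R^n$ that are not faithful on $\Phi(E)$ is Haar null. If $X^*$ is separable, this set is also null for $\gamma\times\dots\times\gamma$, for every non-degenerate Gaussian measure $\gamma$ on $X^*$.
\end{theorem}

For $n=1$ the last statement means that the exceptional set is Aronszajn null, by \cite{csornyei}.

The measure in Theorem \ref{thm} depends on $E$, whereas in the classical theorem it does not. This cannot be avoided. We finish the paper by showing, in Theorem \ref{thm:no}, that in an infinite dimensional Banach space no random Lipschitz map is almost surely faithful on each set of finite measure.

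Let us describe the proof of Theorem \ref{thm}. The set of \cite{bcw} is purely unrectifiable, but its linear images in the plane are rectifiable. We will construct a Lipschitz map $H\colon X\to\R^{n+1}$ that rules out this behaviour: if $S\subset E$ is purely unrectifiable, then so is $(g,H)(S)$, for \emph{every} Lipschitz $g$. The classical theorem can then be applied to these Euclidean sets. To handle all $g$ at once, we define the rank of a Lipschitz map at a point, in the spirit of the independent functions of Cheeger \cite{cheeger} and Keith \cite{keith}. A map with rectifiable image has rank at most $n$, and adding coordinates cannot lower the rank. So it is enough to find maps of rank $n+1$, except on a part of $S$ all of whose Lipschitz images in $\R^n$ are null. (Such a part can have positive measure, see \cite{ak}.)

The existence of these maps is Proposition \ref{p:main}. It is closely related to the rectifiability of $n$-dimensional charts of finite $\H$-measure in Lipschitz differentiability spaces, due to Bate and Li \cite{bate-li} and Bate and Weigt \cite{bate-weigt}. We have to work with a weaker notion of differentiability, and we give a direct proof that uses neither their results nor Alberti representations. Some of its ingredients are familiar. Functions are added up at widely separated scales as in \cite{am,bate-structure}, the derivative is treated as a derivation in the sense of Weaver \cite{weaver}, and singular integrals are used as in \cite{allard,bate-weigt,dpr}.

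\bigskip
We normalise $\H$ by using the sums $\sum(\diam S_i)^n$. The symbol $|\cdot|$ stands for the Euclidean norm and for Lebesgue outer measure, and $B(x,r)$ is always a Euclidean ball. Lipschitz maps into Euclidean spaces will be extended from subsets of $X$ to all of $X$ without comment.

\section{The rank of a Lipschitz map}\label{s:rank}

We may assume that $X$ is complete and that $E$ is Borel. Indeed, Lipschitz maps extend uniquely to the completion, $E$ lies in a Borel set of $\sigma$-finite measure, and pure unrectifiability does not depend on the ambient space. Let $\mu$ be the restriction of $\H$ to $E$. For points of $E$, ``a.e.''\ refers to $\mu$. Since $E$ is separable, each of its Borel subsets is, up to a null set, a countable disjoint union of compact sets of finite measure.

By Kirchheim \cite{kirchheim}, a Lipschitz image of a subset of $\R^n$ is covered, up to an $\H$-null set, by countably many compact sets that are bi-Lipschitz equivalent to subsets of $\R^n$. Fix a maximal disjoint family of such compact subsets of $E$ of positive measure. It is countable. We denote its union by $R$ and call its members the \emph{pieces} of $R$. Then $U:=E\setminus R$ is purely unrectifiable.

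Let $u\colon X\to\R$ be Lipschitz. With each countable Borel partition $\{B_i\}$ of $E$ we associate the function $\sum_i\Lip(u|_{B_i})1_{B_i}$, and we let $[u]$ be the essential infimum of all these functions. Refining a partition decreases the function, so $[u]$ is the a.e.\ limit of a decreasing sequence of them. This gives the following properties, for every Borel set $B\subset E$.
\begin{itemize}
\item[(L1)] $[u+v]\le[u]+[v]$ and $[tu]=|t|[u]$ a.e., and $[u]\le\Lip(u|_B)$ a.e.\ on $B$.
\item[(L2)] If $[u]<\theta$ a.e.\ on $B$ then, up to a null set, $B$ is a countable disjoint union of compact sets on each of which $u$ is $\theta$-Lipschitz.
\end{itemize}

Let $V$ be a linear space of Lipschitz functions that is separable for the seminorm $\Lip$. Choose Borel representatives of $[u]$ for $u$ in a countable dense $\mathbb Q$-linear subspace, discard a null set, and extend by continuity. We obtain seminorms $[\,\cdot\,]_x$ on $V$ such that $[u]_x\le\Lip u$, the function $(u,x)\mapsto[u]_x$ is Borel, and $[u]_x=[u](x)$ a.e.\ for each $u\in V$. These seminorms are unique for a.e.\ $x$. Whenever we use them, $V$ is the closed span of the countably many functions under discussion.

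For a Lipschitz map $G\colon X\to\R^k$, we define $\rk G(x)$ to be the rank of the linear map $\xi\mapsto\xi\cdot G$ from $\R^k$ to the normed space
$$V_x:=V/\{u:[u]_x=0\}.$$
The rank is a Borel function, and by (L1) its values a.e.\ on $B$ depend only on $G|_B$. Clearly $\rk(g,G)\ge\rk G$. Since the rank of a linear map is lower semicontinuous,
\begin{equation}\label{lsc}
\Lip(G_j-G)\to0\quad\text{implies}\quad\liminf_j\rk G_j\ge\rk G\ \text{ a.e.}
\end{equation}

There is also a chain rule. If $u$ and $q\colon X\to\R^k$ are Lipschitz, $\varphi\in C^1(\R^k)$, and $u=\varphi\circ q$ on $B$, then
\begin{equation}\label{chain}
[u-\nabla\varphi(q(x))\cdot q]_x=0\quad\text{for a.e. }x\in B.
\end{equation}
To see this, divide $B$ into sets $B_i$ such that $q(B_i)$ lies in a ball on which $\nabla\varphi$ is within $\eps$ of a constant $\xi_i$. Then $u-\xi_i\cdot q$ is $\eps\Lip q$-Lipschitz on $B_i$, so the left side of \eqref{chain} is at most $2\eps\Lip q$ a.e.

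We will use one elementary estimate twice. Let $p\colon X\to\R^n$ be 1-Lipschitz and let $e$ be a unit vector. If $\diam S\le s$ and $e\cdot p$ oscillates by at most $\theta s$ on $S$, then $p(S)$ lies in a box with sides $s,\dots,s,\theta s$, and so
\begin{equation}\label{box}
|p(S)|\le\theta s^n.
\end{equation}
In particular $|p(B)|\le\theta\H(B)$ if $e\cdot p$ is $\theta$-Lipschitz on $B$, and always $|p(B)|\le\H(B)$.

We call $(K,p)$ a \emph{chart} if $K\subset E$ is compact, $0<\mu(K)<\infty$, the map $p\colon X\to\R^n$ is 1-Lipschitz and injective on $K$, and there is a $0<c\le1$ such that
\begin{equation}\label{chart}
|p(B)|\ge c\,\mu(B)\quad\text{for every Borel }B\subset K.
\end{equation}
Each piece of $R$ is a chart, with $p$ bi-Lipschitz on it. In general $p$ need not be bi-Lipschitz on any subset of $K$ of positive measure.

\begin{lemma}\label{l:chart}
\begin{itemize}
\item[(i)] If $S\subset E$ is Borel, $p\colon X\to\R^n$ is 1-Lipschitz and $|p(S)|>0$, then there is a chart $(K,p)$ with $K\subset S$.
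\item[(ii)] In a chart, $c|\xi|\le[\xi\cdot p]_x\le|\xi|$ for a.e.\ $x\in K$ and all $\xi\in\R^n$.
\item[(iii)] If $G=\varphi\circ p$ on a chart $(K,p)$, with $\varphi\in C^1(\R^n,\R^k)$, then $\rk G(x)$ is the rank of $\varphi'(p(x))$ for a.e.\ $x\in K$.
\end{itemize}
\end{lemma}

\begin{proof}
In (i) we may assume that $S$ is compact and of finite measure. Then $p\colon S\to p(S)$ has a Borel right inverse, which by Luzin's theorem is continuous on a compact set of positive measure. The image $K_0$ of this set is compact and $p$ is injective on it. So $B\mapsto|p(B)|$ is a non-zero measure on $K_0$ that is bounded by $\mu$. Let $K$ be a compact set of positive measure on which its density is bounded away from zero.

If $e$ is a unit vector and $[e\cdot p]<\theta<c$ on a subset of $K$ of positive measure, then (L2) and \eqref{box} contradict \eqref{chart}. Applying this to a countable dense set of $e$ proves (ii). Part (iii) follows from (ii) and \eqref{chain}.
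\end{proof}

\begin{lemma}\label{l:faithful}
Let $S\subset E$ be Borel. A Lipschitz map $f\colon X\to\R^n$ is faithful on $S$ if and only if $|f(S\cap U)|=0$ and $\rk f=n$ a.e.\ on $S\cap R$. These maps form a $G_\delta$ subset of $\Lip(X,\R^n)$.
\end{lemma}

\begin{proof}
A subset of $E$ is purely unrectifiable exactly when it meets $R$ in a null set. Therefore $f$ is faithful on $S$ if and only if $|f(S\cap U)|=0$ and no subset of $S\cap R$ of positive measure has a null image. A Lipschitz map on $\R^n$ agrees with a $C^1$ map outside a set of arbitrarily small measure \cite[3.1.16]{federer}. So, up to a null set, $S\cap R$ is a countable union of charts on which $f=\varphi\circ p$ with $\varphi\in C^1$. Such a $\varphi$ is locally bi-Lipschitz where $\det\varphi'\ne0$, and it maps $\{\det\varphi'=0\}$ onto a null set. The first statement now follows from Lemma \ref{l:chart}(iii).

For a compact set $K\subset E$ of finite measure, $|f(K)|$ is an upper semicontinuous function of $f$. By \eqref{lsc} and Fatou's lemma, so is $\mu\{x\in K:\rk f(x)<n\}$. The faithful maps are the common zeros of countably many of these non-negative functions, so they form a $G_\delta$ set.
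\end{proof}

\section{Continuity of the derivative}\label{s:derivative}

In this section and the next we prove the following:

\begin{proposition}\label{p:main}
Let $(K,p)$ be a chart with $K$ purely unrectifiable. Then there is a Lipschitz function $u\colon X\to\R$ such that $\rk(p,u)=n+1$ on a subset of $K$ of positive measure.
\end{proposition}

Suppose that there is no such function. By Lemma \ref{l:chart}(ii), for every Lipschitz $u$ and a.e.\ $x\in K$ there is then a unique vector $Du(x)\in\R^n$ with $[u-Du(x)\cdot p]_x=0$, and
\begin{equation}\label{D}
c|Du(x)-\xi|\le[u-\xi\cdot p]_x\le|Du(x)-\xi|\quad\text{for all }\xi\in\R^n.
\end{equation}
It follows that $Du$ is measurable, that $D$ is linear, and that $|Du|\le\Lip(u|_B)/c$ a.e.\ on any Borel set $B\subset K$. In particular $Du$ depends only on $u|_K$. By \eqref{chain} with $q=(p,u)$,
\begin{equation}\label{leibniz}
D\big(u\,(\varphi\circ p)\big)=(\varphi\circ p)\,Du+u\,(\nabla\varphi)\circ p\quad\text{for }\varphi\in C^1(\R^n).
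\end{equation}

The first step is to show that $D$ is automatically continuous.

\begin{lemma}\label{l:continuous}
If $u_j\colon K\to\R$ are 1-Lipschitz and $u_j\to0$ uniformly, then $Du_j\to0$ weakly in $L^2(K,\mu)$.
\end{lemma}

\begin{proof}
Otherwise a subsequence of $Du_j$ converges weakly to some $\zeta\neq0$. By Mazur's lemma, after replacing the $u_j$ by convex combinations of later terms and passing to a subsequence, we may assume that $Du_j\to\zeta$ a.e. Choose $\xi\ne0$ in the essential range of $\zeta$ and put $\theta=c|\xi|/64$. By Egorov's theorem, after passing to a further subsequence, there is a compact set $K_0\subset K$ with $m:=\mu(K_0)>0$ such that
$$\sup_{K_0}|\zeta-\xi|<\theta/2,\qquad\sum_j\sup_{K_0}|Du_j-\zeta|<\theta/2.$$

We will choose $j_1<j_2<\cdots$ and put
$$v_k=u_{j_1}-u_{j_2}+\dots+(-1)^{k+1}u_{j_k}.$$
Let $\xi_k=\xi$ for odd $k$ and $\xi_k=0$ for even $k$. However the indices are chosen, $|Dv_k-\xi_k|<\theta$, and hence $[v_k-\xi_k\cdot p]<\theta$, a.e.\ on $K_0$.

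Suppose that $j_1,\dots,j_k$ have been chosen. Taking finitely many of the compact sets given by (L2), we find a compact set $K_k\subset K_0$ with $\mu(K_0\setminus K_k)<2^{-k-1}m$, and an $r_k>0$, such that
\begin{equation}\label{flat}
v_k-\xi_k\cdot p\ \text{ is $\theta$-Lipschitz on each subset of $K_k$ of diameter at most $r_k$.}
\end{equation}
We may assume that $r_k$ decreases to zero. Cover $K_0$ by finitely many sets $O_{k,i}$, with numbers $s_{k,i}>0$ satisfying
$$\diam O_{k,i}\le s_{k,i}\le r_k,\qquad\sum_is_{k,i}^n\le2m.$$
Put $s_k=\min_is_{k,i}$, and choose $j_{k+1}$ so that $\|u_{j_{k+1}}\|_\infty\le2^{-k}\theta\min(s_1,\dots,s_k)$. Then $v_k$ converges uniformly to a function $v$, and
\begin{equation}\label{tail}
\|v-v_k\|_\infty\le\theta s_k.
\end{equation}

The set $K_\infty=\bigcap_kK_k$ has measure greater than $m/2$. If $x,y\in K_\infty$ and $r_{k+1}<d(x,y)\le r_k$, we write $v=v_k\pm u_{j_{k+1}}+(v-v_{k+1})$ and obtain from \eqref{flat} and \eqref{tail} that
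$$|v(x)-v(y)|\le(|\xi|+\theta)d(x,y)+d(x,y)+2\theta s_{k+1}\le(|\xi|+1+3\theta)d(x,y).$$
Since $v$ is bounded, it is Lipschitz on $K_\infty$. So \eqref{D} applies to a Lipschitz extension of $v|_{K_\infty}$. Together with (L2), this gives finitely many disjoint compact sets $B_l\subset K_\infty$ of total measure greater than $m/2$, and vectors $\eta_l$, such that $v-\eta_l\cdot p$ is $\theta$-Lipschitz on $B_l$.

Each $\eta_l$ is at distance at least $|\xi|/2$ from one of $0$ and $\xi$. Hence there is a union $B$ of some of the $B_l$, with $\mu(B)>m/4$, and a choice of parity, such that $|\eta_l-\xi_k|\ge|\xi|/2$ for all these $l$ and all $k$ of that parity. Fix such a $k$ with $r_k$ smaller than the distances between the sets $B_l$. Each $O_{k,i}\cap B$ lies in a single $B_l$, and on it the function
$$(\eta_l-\xi_k)\cdot p=(v_k-\xi_k\cdot p)-(v-\eta_l\cdot p)+(v-v_k)$$
oscillates by at most $4\theta s_{k,i}$. By \eqref{chart} and \eqref{box},
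$$\frac{cm}4<|p(B)|\le\frac{8\theta}{|\xi|}\sum_is_{k,i}^n\le\frac{16\theta m}{|\xi|}=\frac{cm}4,$$
which is a contradiction.
\end{proof}

\section{Rectifiability of the set $K$}\label{s:rect}

We keep the assumptions of Section \ref{s:derivative}, and show that $K$ cannot be purely unrectifiable. We identify $K$ with $A=p(K)\subset\R^n$. Thus $A$ carries a metric $d(x,y)\ge|x-y|$, and $\mu$ is comparable to Lebesgue measure on $A$. We write
$$K(x,r)=\{y\in A:d(x,y)<r\}\subset B(x,r).$$

We recall the following facts from \cite[Chapter 3]{weaver}. The space of Lipschitz functions on $K$, modulo constants, is the dual of the Lipschitz-free space of $K$. The elements of the free space are the functionals $u\mapsto\sum_ka_k(u(y_k)-u(x_k))$ with $\sum_k|a_k|d(x_k,y_k)<\infty$. On bounded sets of functions vanishing at a base point, the weak$^*$ topology is that of pointwise convergence, which on the compact set $K$ is the same as uniform convergence.

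By Lemma \ref{l:continuous}, each coordinate of $u\mapsto\int_ADu\,dx$ is weak$^*$ continuous on bounded sets. By the Krein-\v Smulian theorem it belongs to the free space. So there are $a_k\in\R^n$ and $x_k,y_k\in A$ such that, for every $d$-Lipschitz function $u$,
\begin{equation}\label{molecules}
\int_ADu\,dx=\sum_ka_k\big(u(y_k)-u(x_k)\big),
\end{equation}
and such that
$$\nu:=\sum_k|a_k|\,d(x_k,y_k)\,(\delta_{x_k}+\delta_{y_k})$$
is a finite measure. The point is that $\nu$ is atomic, so \eqref{molecules} is an integration by parts formula whose error is negligible near almost every point. To use it we need the following variant of Allard's strong constancy lemma \cite{allard}.

\begin{lemma}\label{l:compact}
Let $W_j\colon\R^n\to[0,1]$ be measurable, and suppose that
$$\nabla W_j=b_j+m_j+\Div F_j$$
in the sense of distributions. Assume that $W_j$ and $b_j$ vanish outside $B(0,1)$, that $|b_j|\le\Lambda$, and that $m_j$ and $F_j$ are compactly supported vector and matrix valued measures whose total variations tend to zero. Then a subsequence of $W_j$ converges in $L^1$ to a $\Lambda$-Lipschitz function.
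\end{lemma}

\begin{proof}
After mollifying at sufficiently small scales, we may assume that all terms are smooth, with $W_j$ and $b_j$ supported in $B(0,2)$. If $\Gamma$ is the fundamental solution of the Laplacian, then
$$W_j=\sum_i\partial_i\Gamma*(b_j)_i+\sum_i\partial_i\Gamma*(m_j)_i+\sum_{i,l}\partial_i\Gamma*\partial_l(F_j)_{il}.$$
Since $\nabla\Gamma$ is locally integrable and bounded outside $B(0,1)$, the first sums are bounded and equicontinuous on $B(0,2)$, and the second sums tend to zero in $L^1(B(0,2))$. The third sums tend to zero in measure, because the operators $\partial_i\partial_l\Delta^{-1}$ are of weak type $(1,1)$, see \cite[Chapters II and III]{stein}. So a subsequence of $W_j$ converges in measure and, being bounded, in $L^1$. The gradient of the limit is the distributional limit of the $b_j$, so it is bounded by $\Lambda$.
\end{proof}

\begin{lemma}\label{l:fill}
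Let $\tau=c/8$. For a.e.\ $x\in A$ and all sufficiently small $r>0$,
\begin{equation}\label{fill}
|B(x,\tau r)\setminus K(x,r)|\le2^{-n-2}|B(x,\tau r)|.
\end{equation}
\end{lemma}

\begin{proof}
Since $\nu$ is singular, $\nu(B(x,r))=o(r^n)$ for a.e.\ $x$. A set of finite $\H$-measure in a metric space has positive upper density at almost all of its points \cite[2.10.19]{federer}. So by \eqref{chart}, for a.e.\ $x\in A$ the function $\Theta(r)=|K(x,r)|/r^n$ satisfies $\limsup_{r\to0}\Theta(r)>0$. Fix an $x$ with both properties.

Let $w_r=\max(r-d(x,\cdot),0)$ on $A$, and $w_r=0$ on $\R^n\setminus A$. For $\varphi\in C_c^\infty(\R^n)$, equations \eqref{leibniz} and \eqref{molecules} give
\begin{multline*}
\int_A(w_r\nabla\varphi+\varphi\,Dw_r)\\
=\sum_ka_k\big(w_r(y_k)-w_r(x_k)\big)\varphi(y_k)+\sum_ka_kw_r(x_k)\big(\varphi(y_k)-\varphi(x_k)\big).
\end{multline*}
Let $\lambda_k$ be the uniform probability measure on the Euclidean segment $[x_k,y_k]$. The identity says that $\nabla w_r=b+m+\Div F$, where $b=1_ADw_r$,
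$$m=-\sum_ka_k\big(w_r(y_k)-w_r(x_k)\big)\delta_{y_k},\qquad F=\sum_kw_r(x_k)\,a_k\otimes(y_k-x_k)\,\lambda_k.$$
Here $|b|\le1/c$, and $b=0$ a.e.\ outside $B(x,r)$. A term of $m$ or $F$ vanishes unless $x_k$ or $y_k$ lies in $B(x,r)$. Hence the total variations satisfy
$$\|m\|\le\nu(B(x,r)),\qquad\|F\|\le r\,\nu(B(x,r)).$$
Passing to $W_r(z)=w_r(x+rz)/r$ multiplies these by $r^{-n}$ and $r^{-n-1}$ respectively. So Lemma \ref{l:compact}, with $\Lambda=1/c$, applies to $W_{r_j}$ whenever $r_j\to0$.

We claim that for every $\delta>0$ there is an $r(\delta)>0$ such that
\begin{equation}\label{step}
\text{if $r<r(\delta)$ and $\Theta(\tau r)\ge\delta$, then \eqref{fill} holds.}
\end{equation}
If not, take counterexamples $r_j\to0$ for which $W_{r_j}$ converges in $L^1$ to a $1/c$-Lipschitz function $W$. We have $W_{r_j}\ge1-\tau$ on a subset of $B(0,\tau)$ of measure at least $\delta\tau^n$. Therefore $W\ge1-\tau$ at some point of the closure of $B(0,\tau)$, and so $W\ge1-\tau-2\tau/c>1/2$ on all of $B(0,\tau)$. It follows that the measure of $\{z\in B(0,\tau):W_{r_j}(z)=0\}$ tends to zero. But $W_r(z)>0$ exactly when $x+rz\in K(x,r)$. So \eqref{fill} holds for large $j$, which proves the claim.

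Note that \eqref{fill} implies $\Theta(r)\ge|B(0,\tau)|/2$. Fix a $\delta>0$ smaller than both this number and $\limsup_{r\to0}\Theta(r)$. There are arbitrarily small $s$ with $\Theta(s)\ge\delta$. Starting from such an $s$ and applying \eqref{step} repeatedly, we get $\Theta(\tau^{-k}s)\ge\delta$ for as long as $\tau^{-k}s<r(\delta)$. Since $|K(x,r)|$ increases with $r$, this shows that $\Theta(r)\ge\delta\tau^n$ for every $r<r(\delta)$. One more application of \eqref{step}, with $\delta\tau^n$ in place of $\delta$, finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:main}]
By Lemma \ref{l:fill} there are $\rho>0$ and a set $A'\subset A$, of positive outer measure and Euclidean diameter less than $\tau\rho$, such that \eqref{fill} holds for all $x\in A'$ and $r<\rho$. Let $x,x'\in A'$ be distinct, and put $r=|x-x'|/\tau$. The set $B(x,\tau r)\cap B(x',\tau r)$ contains a ball of radius $\tau r/2$, so by \eqref{fill} it contains a point of $K(x,r)\cap K(x',r)$. Therefore
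$$d(x,x')\le2|x-x'|/\tau.$$
Thus $(p|_K)^{-1}$ is Lipschitz on $A'$, and its image has $\H$-measure at least $|A'|>0$. This contradicts the pure unrectifiability of $K$.
\end{proof}

\section{Projections of the set $E$}\label{s:projection}

We first combine the functions given by Proposition \ref{p:main} into a single map.

\begin{lemma}\label{l:generic}
Let $G,G'\colon X\to\R^k$ and $g\colon X\to\R^n$ be Lipschitz.
\begin{itemize}
\item[(i)] For almost every $t\in\R$, we have $\rk(G'+tG)\ge\rk G$ a.e.
\item[(ii)] For almost every $n\times k$ matrix $M$, we have $\rk(g+MG)=n$ a.e.\ on the set $\{\rk G\ge n\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $x$, and represent the linear maps into the finite dimensional space $V_x$ by matrices. In (i), take a non-zero minor of $G$ of maximal size. The same minor of $G'+tG$ is a polynomial in $t$ with non-zero leading coefficient, so it vanishes for only finitely many $t$. In (ii), if $\rk G(x)\ge n$, choose $M_0$ with $\rk(M_0G)(x)=n$. Then some $n\times n$ minor of $g+MG$ is a polynomial in $M$ that is non-zero at $tM_0$ for large $t$. It therefore vanishes only on a null set. Both statements now follow from Fubini's theorem.
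\end{proof}

Take a maximal disjoint family of compact subsets of $U$ of positive measure, on each of which some Lipschitz map $X\to\R^{n+1}$ has rank $n+1$ a.e. This family is countable. Let $U_+$ be its union and $U_0=U\setminus U_+$. By Proposition \ref{p:main} and maximality, $U_0$ contains no chart. So by Lemma \ref{l:chart}(i),
\begin{equation}\label{invisible}
|q(U_0)|=0\quad\text{for every Lipschitz }q\colon X\to\R^n.
\end{equation}

On each piece of $R$, some Lipschitz map into $\R^{n+1}$ has rank $n$ a.e., by Lemma \ref{l:chart}(ii). List the maps belonging to all these compact subsets of $U_+$ and $R$ as $H_1,H_2,\dots$. After truncating them outside the corresponding compact sets and multiplying by constants, we may assume that $\|H_j\|_\infty+\Lip H_j\le2^{-j}$. Choose $t_j\in[0,1]$ independently and uniformly, and put
$$H=\sum_jt_jH_j.$$
Apply Lemma \ref{l:generic}(i) in the variable $t_j$, with the other variables fixed. By Fubini's theorem, almost surely $\rk H\ge\rk H_j$ a.e.\ for every $j$. We fix such an $H\colon X\to\R^{n+1}$. It is bounded and Lipschitz, and
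\begin{equation}\label{H}
\rk H\ge n\ \text{ a.e.\ on }R,\qquad\rk H=n+1\ \text{ a.e.\ on }U_+.
\end{equation}

\begin{proposition}\label{p:project}
Let $S\subset E$ be Borel, and let $G\colon X\to\R^k$ be a Lipschitz map with $\rk G\ge n$ a.e.\ on $S\cap R$. Suppose that either
\begin{itemize}
\item[(a)] $\rk G\ge n+1$ a.e.\ on $S\cap U_+$, or
\item[(b)] $k=n$, $\rk G=n$ a.e.\ on $S\cap U_+$, and $|G(S\cap U)|=0$.
\end{itemize}
Then for every Lipschitz $g\colon X\to\R^n$, the map $g+MG$ is faithful on $S$ for almost every $n\times k$ matrix $M$.
\end{proposition}

\begin{proof}
We first show that $\tilde E:=(g,G)(S\cap U)\subset\R^{n+k}$ is purely unrectifiable. Otherwise $\tilde E$ meets a $C^1$ graph in a set of positive $\H$-measure. Write this graph as $\varphi(\R^n)$, where $\varphi$ is $C^1$ and $\pi\circ\varphi=\id$ for a linear map $\pi$. Let $S'$ be the Borel set of points of $S\cap U$ that $(g,G)$ maps into the graph, and let $p=\pi\circ(g,G)$. After rescaling $\pi$ and the parameter of $\varphi$, we may assume that $p$ is 1-Lipschitz. On $S'$ we have $(g,G)=\varphi\circ p$, and so $|p(S')|>0$.

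By Lemma \ref{l:chart}(i) there is a chart $(K,p)$ with $K\subset S'$. By \eqref{invisible} and \eqref{chart}, almost all of $K$ lies in $U_+$. On $K$ we have $G=\psi\circ p$, where $\psi$ consists of the last $k$ coordinates of $\varphi$. By Lemma \ref{l:chart}(iii), $\rk G(x)$ is the rank of $\psi'(p(x))$ for a.e.\ $x\in K$. This is at most $n$, which contradicts (a). In case (b) we get $\det\psi'\neq0$ a.e.\ on $p(K)$. Then $|G(K)|=|\psi(p(K))|>0$, which is again a contradiction.

Up to an $\H$-null set, $\tilde E$ is a countable union of compact sets of finite measure. So the Besicovitch-Federer theorem shows that almost every orthogonal projection of $\tilde E$ onto an $n$-plane is null. Whether a surjective linear map $\R^{n+k}\to\R^n$ sends $\tilde E$ onto a null set depends only on its kernel. Hence
$$|(Lg+MG)(S\cap U)|=0$$
for almost every pair of matrices $L,M$. Fix an invertible $L$ for which this holds for almost every $M$, and multiply by $L^{-1}$. We obtain $|(g+MG)(S\cap U)|=0$ for almost every $M$. Lemmas \ref{l:generic}(ii) and \ref{l:faithful} complete the proof.
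\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
By \eqref{H}, case (a) of Proposition \ref{p:project} applies with $S=E$, $G=H$ and $g=0$. Using also Lemma \ref{l:generic}(ii), we find a matrix $M_0$ such that $h:=M_0H$ satisfies $|h(U)|=0$ and has rank $n$ a.e.\ on $R\cup U_+$. Case (b), with $G=h$, now gives the first statement of the theorem.

In particular the faithful maps are dense in $\Lip(X,\R^n)$. By Lemma \ref{l:faithful} they form a $G_\delta$ set, so its complement is Borel and meagre. Every translate of the complement is null for the distribution of $Mh$, where $M$ is uniform in the unit ball of matrices. So the complement is also Haar null.
\end{proof}

\section{Conclusion}\label{s:conclusion}

We now return to Banach spaces.

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Choose bounded linear maps $P\colon X\to\R^{n+1}$ and $J\colon\R^{n+1}\to X$ with $PJ=\id$, and put $\Phi=\id+tJH$. For small $t>0$, the map $\Phi-\id$ has the required range and bounds. Then $\Phi$ is bi-Lipschitz, so a linear map $T$ is faithful on $\Phi(E)$ if and only if $T\Phi$ is faithful on $E$. Since $P\Phi=P+tH$, Lemma \ref{l:generic}(i) allows us to choose $t$ so that $\rk(P\Phi)\ge\rk H$ a.e. By Proposition \ref{p:project}(a), for every $T$ the map $(T+MP)\Phi$ is faithful on $E$ for almost every $M$. The exceptional set is Borel by Lemma \ref{l:faithful}, and so it is Haar null.

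Now let $\gamma$ be a non-degenerate Gaussian measure on the separable space $X^*$. Its Cameron-Martin space is dense, and translations by elements of this space preserve $\gamma$-null sets \cite{bogachev}. Choose $P_j\to P$ whose coordinates lie in the Cameron-Martin space. By \eqref{lsc}, the sets
$$E_j=\{x\in E:\rk(P_j\Phi)(x)\ge\rk H(x)\}$$
cover almost all of $E$. Let $N_j$ be the Borel set of those $T$ for which $T\Phi$ is not faithful on $E_j$. By Proposition \ref{p:project}(a), for every $T$ we have $T+MP_j\notin N_j$ for almost every $M$. By Fubini's theorem, some translate $N_j-MP_j$ is null for $\gamma\times\dots\times\gamma$, and therefore so is $N_j$. If $T\notin\bigcup_jN_j$, then $T\Phi$ is faithful on $E$.
\end{proof}

\bigskip
It remains to show that the measure in Theorem \ref{thm} has to depend on the set. By a \emph{random Lipschitz map} we mean a family of Lipschitz maps $f$, indexed by a probability space, such that each $f(x)$ is a random variable.

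\begin{theorem}\label{thm:no}
Let $X$ be an infinite dimensional Banach space, let $Q\subset X$ be an $n$-dimensional parallelepiped, and let $f\colon X\to\R^n$ be a random Lipschitz map. For every $\eps>0$ there is a compact purely unrectifiable set $E\subset X$ with $\H(E)<\infty$ such that $|f(Q)\setminus f(E)|<\eps$ with probability at least $1-\eps$.
\end{theorem}

In particular, if $f$ is almost surely faithful on $Q$ and $\eps$ is small, then with positive probability $f$ is not faithful on $E$. As in \cite{bcw,depauw}, the set $E$ is a graph with jumps at a sequence of scales. Here the directions of the jumps are chosen so that $f$ hardly notices them.

\begin{proof}
By passing to a subspace we may assume that $X$ is separable. After replacing $f$ by $0$ on an event of small probability and rescaling, we may also assume that $\Lip f\le1$. It is then enough to make $\EE|f(Q)\setminus f(E)|$ arbitrarily small. Write $X=\R^n\oplus Z$ with $Z$ closed and, after a translation, $Q=[0,1]^n$. Let $\pi\colon X\to\R^n$ be the projection. The constants $C$ below depend only on $n$ and on the norm that $X$ induces on $\R^n$.

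We start with a consequence of degree theory. Let $I$ be a cube of side $r$, let $a\colon I\to\R^n$ be a 1-Lipschitz affine map, and let $f_1,f_2\colon I\to\R^n$ be continuous and within $\lambda r$ of $a$, where $\lambda\le2$. A point of $f_1(I)$ at distance greater than $\lambda r$ from $a(\partial I)$ lies in $a(I)\setminus a(\partial I)$. Then $a$ is invertible and $f_2$ has degree $\pm1$ at this point. Therefore
\begin{equation}\label{degree}
|f_1(I)\setminus f_2(I)|\le C\lambda r^n.
\end{equation}

By a \emph{stage of size $r$} we mean a set $F=\bigcup_I(I+z_I)$, where $I$ runs over the closed dyadic subcubes of $Q$ of side $r$, and $z_I\in Z$. We claim that, given $F$ and $\eta>0$, there is a stage $F'$ of size $r'\le r/10$ such that $\EE|f(F)\setminus f(F')|<\eta$ and
\begin{equation}\label{jump}
z_{I'}=z_I+w+\sigma(I')\,r'u\quad\text{for }I'\subset I.
\end{equation}
Here $w,u\in Z$ satisfy $\|w\|\le r/10$ and $\|u\|=1$, and $\sigma(I')\in\{0,1\}$ alternates in the first coordinate direction.

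By the area formula, almost every $y\in f(F)$ is the image of an interior point of some $I+z_I$ at which $f|_{I+z_I}$ has an invertible derivative. By the stability of the degree, such a $y$ lies in $f(F+w)$ for all small $w$. So, by dominated convergence,
\begin{equation}\label{shift}
\EE|f(F)\setminus f(F+w)|<\eta/2\quad\text{for all sufficiently small }w.
\end{equation}

Let $N$ be large. Dvoretzky's theorem gives unit vectors $u_1,\dots,u_N\in Z$ with $\|\sum c_iu_i\|\le2(\sum c_i^2)^{1/2}$ for all $c_i$. Let $Y$ be their span. Every linear $T\colon Y\to\R^n$ of norm at most $1$ satisfies $\sum_i|Tu_i|^2\le4n$. By the theorems of Rademacher and Fubini, we can choose $w\in Y$, with $\|w\|\le r/10$ and satisfying \eqref{shift}, such that almost surely $f$ is differentiable along $\R^n\oplus Y$ at almost every point of $F+w$. For one of the vectors $u=u_i$ we then have
$$\EE\int_{F+w}|\partial_uf|\le2(n/N)^{1/2},$$
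where we integrate with respect to Lebesgue measure on the cubes.

Divide $F+w$ into cubes of side $r'$, and let $I_x$ be the one containing a point $x$ of differentiability. On $I_x$, both $f$ and $f(\cdot+r'u)$ are within $(|\partial_uf(x)|+o(1))r'$ of the affine approximation of $f$ at $x$, as $r'\to0$. By \eqref{degree},
$$(r')^{-n}|f(I_x)\setminus f(I_x+r'u)|\le C|\partial_uf(x)|+o(1),$$
and the left side is at most $C$. Its integral over $F+w$ bounds $|f(F+w)\setminus f(F')|$. Hence, by Fatou's lemma,
$$\limsup_{r'\to0}\EE|f(F+w)\setminus f(F')|\le C(n/N)^{1/2}.$$
Taking $N$ large and then $r'$ small proves the claim.

Starting from $F_0=Q$, we obtain stages $F_k$ of size $r_k$ for which the sum $\sum_k\EE|f(F_k)\setminus f(F_{k+1})|$ is as small as we like. By \eqref{jump}, the closed sets
$$F_k+\{z\in Z:\|z\|\le r_k/4\}$$
decrease. Let $E$ be their intersection. The $k$th set consists of $r_k^{-n}$ parts of diameter at most $Cr_k$, one above each cube. Hence $E$ is compact, and
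\begin{equation}\label{luzin}
\H(E\cap\pi^{-1}(B))\le C|B|
\end{equation}
for every compact, and therefore for every Borel, set $B\subset Q$. Each point of $F_k$ is within $r_k/4$ of $E$, so $\bigcap_kf(F_k)\subset f(E)$. Consequently $\EE|f(Q)\setminus f(E)|$ is as small as we like.

Finally, suppose that $E$ is not purely unrectifiable. Then it contains a compact set of positive measure with a bi-Lipschitz parametrization $\varphi$. By \eqref{luzin}, $\pi\circ\varphi$ sends no set of positive measure onto a null set, so it is bi-Lipschitz on a set of positive measure. Thus there are a Borel set $B\subset Q$ of positive measure, disjoint from the boundaries of the dyadic cubes, and a Lipschitz map $\psi\colon B\to E$ with $\pi\circ\psi=\id$.

Take a density point of $B$. Let $I$ be the cube of side $r_k$ that contains it, and let $I'$ be a neighbour of $I$ in the first coordinate direction that lies in the same cube of side $r_{k-1}$. There are $y\in B\cap I$ and $y'\in B\cap I'$ with $\|y-y'\|=o(r_k)$ as $k\to\infty$. But $\|z_I-z_{I'}\|=r_k$ by \eqref{jump}, and so
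$$\|\psi(y)-\psi(y')\|\ge r_k/2-o(r_k).$$
This is impossible for a Lipschitz map.
\end{proof}

\end{document}
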